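# Current sheets: zero-energy resonances and the plasmoid instability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider planar current sheets that solve the unforced equations of resistive magnetohydrodynamics exactly, with diffusion, inflow and outflow retained. We find the exact exponent with which perturbations are amplified as the resistivity tends to zero. The upper bound covers all wave numbers and all data of finite energy. This proves the plasmoid instability: a sheet of Sweet–Parker thickness with Lundquist number $S$ amplifies perturbations by the factor $\exp\big((c+o(1))S^{1/4}\big)$, with an explicit $c$, and the dominant wave number is of order $S^{3/8}$. For the nonlinear equations, we show that exponentially small perturbations produce magnetic islands of algebraic size.

## 1. Introduction

Magnetic reconnection releases magnetic energy in solar flares, in the magnetosphere and in fusion devices. It takes place in current sheets, which are thin layers where the magnetic field changes sign. In the Sweet–Parker model, a sheet of length $L$ has thickness $LS^{-1/2}$, where $S$ is the Lundquist number. Plasma enters through the sides of the sheet and leaves along it at the Alfvén speed. The present picture of fast reconnection rests on the prediction that such a sheet breaks up when $S$ is large. According to Tajima and Shibata [17] and Loureiro, Schekochihin and Cowley [11], perturbations grow at a rate of order $S^{1/4}$ per Alfvén transit time and form a chain of about $S^{3/8}$ magnetic islands. This is the *plasmoid instability*.

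The prediction comes from the tearing mode theory of Furth, Killeen and Rosenbluth [7] and Coppi, Galvão, Pellat, Rosenbluth and Rutherford [5]. Three steps of its derivation are formal. First, inner and outer expansions are matched while the wave number tends to zero together with the resistivity. Second, one branch of normal modes is assumed to dominate all perturbations, although the problem is not normal (see [20] for numerical work on this point). Third, the sheet is frozen, although it is stretched and diffuses while the perturbation grows. We know of no proof of the predicted laws. Variational stability criteria for static resistive equilibria go back to Barston [1] and Tasso [18]. Recent rigorous work gives solutions whose magnetic topology changes [3] and long-wave instabilities of shear flows in a constant field [6], but it does not treat this problem.

We prove these laws by adapting Golovaty's approach to quantum graphs [8]. There, a Schrödinger operator with a Coulomb singularity at a vertex is perturbed in a core of width $\varepsilon$ by terms of size up to $\varepsilon^{-2}$. In the limit the core becomes a coupling condition, which is read off from zero-energy solutions. The Coulomb term is controlled by cutting it off so that its logarithmic divergence cancels.

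A current sheet with profile $B$ has a similar structure. Its ideal energy is governed by the operator $-d^2/dz^2+B''/B$, which has a Coulomb singularity at the zero of $B$. This zero cuts the line into two edges, and on each edge $B$ is a bounded zero-energy solution. Resistivity supplies a core of strength $\varepsilon^{-2}$. For long waves, we show that the core couples the amplitudes of the two zero-energy solutions, and we compute the coupling. For short waves, a cut-off Coulomb potential together with a $\delta$-like term gives a Lyapunov functional. We use the method of [8], but none of its theorems.

Section 2 states the results and compares them with the physical predictions. In Section 3 we put the linearized equations in an exactly symmetric form. Sections 4 and 5 contain the proofs of the linear and nonlinear theorems.

## 2. Main results and discussion

The planar equations of incompressible, inviscid magnetohydrodynamics with resistivity $\eta>0$ are
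$$
A_t+u\cdot\nabla A=\eta\Delta A,\qquad (\Delta\Phi)_t+u\cdot\nabla\Delta\Phi=b\cdot\nabla\Delta A, \tag{2.1}
$$
where $u=(\Phi_y,-\Phi_x)$ is the velocity and $b=(A_y,-A_x)$ is the magnetic field. We use the time $\tau=\eta t\in[0,T]$. Let $a(\tau)$ be smooth and positive with $a(0)=1$. Let $B(\tau,z)$ be a smooth real solution of $B_\tau=a^2B''$, where the prime denotes $\partial_z$. Then
$$
u_0=\eta\,\frac{a_\tau}{a}\,(x,-y),\qquad b_0=\big(aB(\tau,ay),\,0\big) \tag{2.2}
$$
is an exact solution of (2.1) for every $\eta$.

**Definition 1.** The sheet (2.2) is *admissible* if the following conditions hold.

- $B$ and all its $z$-derivatives are bounded, and $\sup_\tau\|B'\|_{L^2}<\infty$.
- $B(\tau,\cdot)$ has exactly one zero $z_0(\tau)$. It is smooth in $\tau$, and $\beta(\tau):=B'(\tau,z_0)>0$.
- With $\hat z=z-z_0(\tau)$,
$$
|\partial_z^jB|\le C(1+|\hat z|^{-1})|B|,\qquad 1\le j\le4. \tag{2.3}
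$$
- Either $B\to B_\pm\ne0$ as $z\to\pm\infty$ uniformly in $\tau$, or $B\in C([0,T];L^2(\mathbb R))$.

In the first case of the last condition we set $p=1$ and $m_\pm=B_\pm^2$. In the second we set $p=2$ and $m_\pm=\int_{\pm\hat z>0}B^2\,dz$. In both cases $m=(m_+^{-1}+m_-^{-1})^{-1}$.

Thus $B$ is a half-bound state of the ideal operator if $p=1$, and a zero-energy eigenfunction if $p=2$. No symmetry of $B$ is assumed.

Perturb $\Phi$ and $A$ by $\varphi(\tau,ay)e^{ikx/a}$ and $\psi(\tau,ay)e^{ikx/a}$, where $k>0$. The variables $x/a$ and $z=ay$ are constant along the flow of $u_0$. Hence the linearization of (2.1) is
$$
\psi_\tau=i\omega B\varphi-a^2K\psi,\qquad (a^2K\varphi)_\tau=i\omega a^2(BK\psi+B''\psi), \tag{2.4}
$$
where
$$
\omega=k/\eta,\qquad l=k/a^2,\qquad K=-\partial_z^2+l^2 .
$$
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mathbb R)$, and put $\|f\|_1^2=\|f'\|^2+l^2\|f\|^2$. Up to a factor independent of time, the energy of the perturbation in one period is
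$$
\mathcal E=a^2\big(\|\varphi\|_1^2+\|\psi\|_1^2\big).
$$
The *amplification* $G(\tau',\tau,k)$ is the supremum of $(\mathcal E(\tau)/\mathcal E(\tau'))^{1/2}$ over all nonzero solutions of (2.4) on $[\tau',\tau]$.

We define the small parameter $\varepsilon$ and the scaled wave number $\kappa$ by
$$
\eta=\varepsilon^{3+1/p},\qquad k=\kappa\,\varepsilon^{1/p},\qquad\text{so that}\quad \omega=\kappa\varepsilon^{-3}.
$$
For $\Lambda>0$ let
$$
J(\Lambda)=\frac{\Lambda^2-1}{2\pi\sqrt\Lambda}\;\frac{\Gamma\big((1+\Lambda)/4\big)}{\Gamma\big((3+\Lambda)/4\big)} .
$$

**Definition 2.** The *instantaneous growth rate* $\gamma(\tau,\kappa)$ is the positive root of
$$
a\beta^2J\Big(\frac{\gamma^{3/2}}{a\beta\kappa}\Big)+m\Big(\frac{\kappa}{a^2}\Big)^p\gamma^{1/2}=0. \tag{2.5}
$$

This is the dispersion relation of [5] in our variables. By Lemma 2 below, $J$ is nondecreasing. Also $J(+0)=-\infty$ and $J(1)=0$. Hence the root exists, is unique and is continuous in $(\tau,\kappa)$. Since $-J(\Lambda)\le C\Lambda^{-1/2}$, we have
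$$
0<\gamma(\tau,\kappa)\le C\min\{\kappa^{2/3},\,\kappa^{(2-4p)/5}\}. \tag{2.6}
$$

**Theorem 1.** *Fix an admissible sheet, a number $\theta>0$ and a compact set $\mathcal K\subset(0,\infty)$. For all sufficiently small $\varepsilon$ the following statements hold.*

*(i) For all $\kappa>0$ and $0\le\tau'\le\tau\le T$,*
$$
G(\tau',\tau,k)\le\varepsilon^{-12}\exp\Big(\varepsilon^{-2}\int_{\tau'}^{\tau}\big(\gamma(\cdot,\kappa)+\theta\big)\Big).
$$

*(ii) For every $\kappa\in\mathcal K$ there is a solution of (2.4) with $\mathcal E(0)=1$ such that, for $\varepsilon^2\le\tau\le T$,*
$$
\min\big\{|\psi(\tau,z_0(\tau))|,\ \mathcal E(\tau)^{1/2}\big\}\ge\varepsilon^{4}\exp\Big(\varepsilon^{-2}\int_0^{\tau}\big(\gamma(\cdot,\kappa)-\theta\big)\Big).
$$

Theorem 1 and (2.6) show that, for each $\tau\in(0,T]$,
$$
\lim_{\varepsilon\to0}\varepsilon^2\ln\sup_{k>0}G(0,\tau,k)=I(\tau):=\max_{\kappa>0}\int_0^\tau\gamma(\cdot,\kappa)>0. \tag{2.7}
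$$
We call a family of wave numbers *dominant* if $\varepsilon^2\ln G(0,\tau,k)\to I(\tau)$ along it. By (i) and (2.6), the corresponding values of $\kappa$ stay in a compact subset of $(0,\infty)$ and accumulate only at maximizers in (2.7).

Next consider solutions of (2.1) whose deviation $w=(u-u_0,b-b_0)$ has period $2\pi a/k$ in $x$. Norms of $w$ are taken over one period. With $y_0=z_0/a$, the *reconnected flux* is
$$
\mathcal R(\tau)=\operatorname*{osc}_{x}\ \min_{|y-y_0|\le1}A(\tau,x,y).
$$
It vanishes for the sheet itself. For small $w$, the regular levels of $A$ that lie between the extreme values of this minimum contain closed field lines in every period. Thus $\mathcal R$ measures the flux in a chain of magnetic islands.

**Theorem 2.** *There is an absolute constant $n_0$ with the following property. Fix an admissible sheet and $\kappa>0$ such that*
$$
\gamma(\tau,j\kappa)<2\gamma(\tau,\kappa)\qquad\text{for all } j\in\mathbb N,\ \tau\in[0,T]. \tag{2.8}
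$$
*Let $\theta>0$ and $N\ge3$. For all sufficiently small $\varepsilon$, system (2.1) has a smooth solution on $0\le\tau\le T$, periodic in the above sense, such that*
$$
\|w(0)\|_{H^N}\le\exp\Big(-\varepsilon^{-2}\int_0^T\big(\gamma(\cdot,\kappa)-\theta\big)\Big),\qquad \mathcal R(T)\ge\varepsilon^{n_0}.
$$

Condition (2.8) holds if $\kappa$ maximizes $\gamma(0,\cdot)$ and $T$ is small. It also holds for any $T$ if $\kappa$ is large, because (2.5) gives $\gamma\sim c(\tau)\kappa^{(2-4p)/5}$ as $\kappa\to\infty$.

Our sheets are infinite in $x$, as in the local model of [11], so the ends of a finite sheet are not described. Theorem 2 follows the islands only to a size that is a power of $\varepsilon$. We do not study their saturation.

### 2.1. Sweet–Parker sheets

Take $a=e^\tau$, so that $u_0=\eta(x,-y)$. The thickness of the sheet and the Alfvén speed are of order one. The outflow reaches the Alfvén speed at the distance $L=1/\eta$. Hence $S=L/\eta=\eta^{-2}$, the thickness is $LS^{-1/2}$, and $\tau$ is measured in Alfvén transit times.

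**Corollary 1.** *Let $a=e^\tau$. Let $B(0,\cdot)$ be smooth and nondecreasing, with bounded derivatives, a simple zero and finite limits $B_-<0<B_+$. Then, for the bounded solution $B$ and every $\tau>0$,*
$$
\sup_{k>0}G(0,\tau,k)=\exp\big((I(\tau)+o(1))\,S^{1/4}\big)\qquad\text{as } S\to\infty,
$$
*and the dominant wave numbers satisfy $kL\asymp S^{3/8}$.*

*Proof.* The heat flow preserves these properties of $B$, so the sheet is admissible with $p=1$. Now $\varepsilon=S^{-1/8}$ and $kL=\kappa S^{3/8}$. Apply (2.7). ∎

An example is $b_0=(e^\tau\operatorname{erf}(y/\sqrt2),0)$, whose thickness is constant. The exponents $1/4$ and $3/8$ are those predicted in [11, 17].

The stretching of the wavelength by the outflow was identified as a stabilizing effect in [2]. It enters (2.5) through $a$. Integrating a frozen growth rate over time is the standard ansatz for evolving sheets [4, 19]. Theorem 1 justifies it to leading exponential order for any fixed stretching history $a(\tau)$.

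### 2.2. The steady sheet

The family (2.2) contains the steady stagnation-point solution of Sonnerup and Priest [16]:
$$
u_0=\eta(x,-y),\qquad b_0=(\mathcal D(y),0),\qquad \mathcal D(y)=\int_0^ye^{(v^2-y^2)/2}\,dv .
$$

**Corollary 2.** *For this solution and every $\tau>0$,*
$$
\sup_{k>0}G(0,\tau,k)=\exp\big((I(\tau)+o(1))\,S^{2/7}\big),
$$
*and the dominant wave numbers satisfy $kL\asymp S^{3/7}$.*

*Proof.* Here $a=e^\tau$ and $B=a^{-1}\mathcal D(z/a)$. At infinity, $\mathcal D\sim1/y$ and $\mathcal D^{(j)}=O(|y|^{-1-j})$. So the sheet is admissible with $p=2$, and $\varepsilon=S^{-1/7}$. ∎

The dependence of the exponents on the far field of the profile was found formally in [15]. Here it reflects the difference between a resonance and an eigenvalue at zero energy.

### 2.3. The Harris sheet and ideal tearing

**Corollary 3.** *Let $a=1$ and $B(0,z)=\tanh z$. If $\eta\to0$ and $\eta^{-1/2}|\ln\eta|\ll t\ll\eta^{-1}$, then*
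$$
\ln\sup_{k>0}G(0,\eta t,k)=(\gamma_*+o(1))\,\eta^{1/2}t,\qquad \gamma_*^2=\max_{0<\Lambda<1}\big(-2\Lambda J(\Lambda)\big).
$$

*Proof.* At $\tau=0$ we have $\beta=1$ and $m=1/2$. With $\Lambda=\gamma^{3/2}/\kappa$, equation (2.5) becomes $\gamma^2=-2\Lambda J(\Lambda)$. Thus $\gamma_*=\max_\kappa\gamma(0,\kappa)$. Apply Theorem 1 with $\tau=\eta t\to0$, and note that $\tau/\varepsilon^2=\eta^{1/2}t\gg|\ln\varepsilon|$. ∎

Numerically $\gamma_*\approx0.623$, attained at $\kappa\approx1.36$. For a sheet of thickness $d$ and length $L$ one has $\eta=L/(dS)$. The growth rate per transit time is then $\gamma_*S^{-1/2}(L/d)^{3/2}$. It is of order one exactly when $d/L\asymp S^{-1/3}$, which is the "ideal tearing" threshold of Pucci and Velli [14].

## 3. Symmetric form of the linearized equations

We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of $\varepsilon$, $k$, $\tau$ and the solution. In this section $\kappa\le\kappa_1$, and constants may depend on $\kappa_1$.

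Once solved for $\varphi_\tau$, system (2.4) is a bounded perturbation of the system $\psi_\tau=-a^2K\psi$, $\varphi_\tau=0$ in every space $H^n\times H^n$. It is therefore well posed. By density it suffices to consider data that belong to all these spaces.

A dot denotes the derivative in the fast time $\sigma=\tau/\varepsilon^2$. Given a solution of (2.4), define $X=(\xi,r)$ by
$$
\xi_\tau=i\omega\varphi,\qquad r=\psi-B\xi,
$$
with any initial value of $\xi$. Note that $r(z_0)=\psi(z_0)$. On $H^1\times H^1$ we introduce the quadratic forms
$$
\begin{gathered}
\mathsf M=a^2(\varepsilon/\kappa)^2\|\xi\|_1^2,\qquad \mathsf D=\varepsilon^{-2}\|r\|^2,\qquad \mathsf P=a^2\big(\|B\xi'+r'\|^2+l^2\|B\xi+r\|^2\big),\\
\mathsf W=\mathsf P-2a^2\operatorname{Re}\langle B'\xi',r\rangle,\qquad \mathsf W_s=s^2\mathsf M+s\mathsf D+\mathsf W,\qquad \mathsf N=\mathsf M+\mathsf D+\mathsf P .
\end{gathered}
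$$
The same letters denote the associated Hermitian forms and the operators into the dual space. For fixed parameters, $\mathsf N^{1/2}$ is an equivalent Hilbert norm on $H^1\times H^1$.

**Proposition 1.** *The pair $X$ satisfies $(\mathsf M\dot X)^{\cdot}+\mathsf D\dot X+\mathsf WX=0$.*

*Proof.* Since $B_\tau=a^2B''$, system (2.4) gives
$$
(\varepsilon/\kappa)^2(a^2K\dot\xi)^{\cdot}+a^2(BK\psi+B''\psi)=0,\qquad \varepsilon^{-2}\dot r+a^2(K\psi+B''\xi)=0 .
$$
Pair these equations with $\tilde\xi$ and $\tilde r$ and add them. The terms without time derivatives equal $a^2$ times
$$
\langle K(B\xi+r),B\tilde\xi+\tilde r\rangle+\langle BB''\xi,\tilde\xi\rangle+\langle B''r,\tilde\xi\rangle+\langle B''\xi,\tilde r\rangle,
$$
which is a Hermitian form. Expanding $\psi'=(B\xi'+r')+B'\xi$ and integrating by parts, we get
$$
\|\psi'\|^2+\langle BB''\xi,\xi\rangle+2\operatorname{Re}\langle B''\xi,r\rangle=\|B\xi'+r'\|^2-2\operatorname{Re}\langle B'\xi',r\rangle .
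$$
So these terms give the form $\mathsf W$. ∎

The term $B''\xi$ that makes the system symmetric comes from the diffusion of the sheet. It is lost if the sheet is frozen.

We have $\|\xi\|_1\lesssim(\kappa/\varepsilon)\mathsf M^{1/2}$ and $\|r\|=\varepsilon\mathsf D^{1/2}$, and the functions $B'$, $B_\tau$, $B'_\tau$ are bounded. Therefore
$$
|\mathsf W-\mathsf P|\lesssim\kappa\sqrt{\mathsf M\mathsf D},\qquad |\dot{\mathsf M}|\lesssim\varepsilon^2\mathsf M,\qquad \dot{\mathsf D}=0,\qquad|\dot{\mathsf P}|+|\dot{\mathsf W}|\lesssim\varepsilon\mathsf N . \tag{3.1}
$$
The first constant does not depend on $\kappa_1$. Moreover $\|\xi\|^2\lesssim\varepsilon^{-2-2/p}\mathsf M$, so
$$
\mathsf M(\dot X)=a^2\|\varphi\|_1^2,\qquad \mathcal E\lesssim\varepsilon^{-4}\big(\mathsf M(\dot X)+\mathsf N(X)\big). \tag{3.2}
$$

For autonomous systems of this type it is classical that the sign of $\mathsf W_s$ decides whether growth at the rate $s$ occurs; compare [1, 10]. We need a slowly varying version. Let $s(\tau)>0$ be smooth. Constants may now depend on bounds for $s$, $1/s$ and $s_\tau$. Write $X=Y\exp\int s\,d\sigma$. Then
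$$
(\mathsf M\dot Y)^{\cdot}+(\mathsf D+2s\mathsf M)\dot Y+\mathsf W_sY+(s\mathsf M)^{\cdot}\,Y=0. \tag{3.3}
$$

**Lemma 1.** *For small $\varepsilon$, the function $E=\mathsf M(\dot Y)+\mathsf W_s(Y)$ satisfies*
$$
\dot E\le-(\mathsf D+2s\mathsf M)(\dot Y)+C\varepsilon\,\mathsf N(Y). \tag{3.4}
$$

*Proof.* Pairing (3.3) with $\dot Y$ gives
$$
\dot E=-2(\mathsf D+2s\mathsf M)(\dot Y)-\dot{\mathsf M}(\dot Y)-2\operatorname{Re}\,(s\mathsf M)^{\cdot}(Y,\dot Y)+(\mathsf W_s)^{\cdot}(Y).
$$
Now use (3.1) and $|\dot s|\lesssim\varepsilon^2$. ∎

## 4. Proof of Theorem 1

### 4.1. Construction of the limit form

We first compute the coupling produced by the core. Solving the layer equations by the Fourier transform is a known device [13]. Here it yields a sharp inequality. We write $\hat V(\nu)=\int e^{-i\nu\zeta}V(\zeta)\,d\zeta$.

**Lemma 2.** *Let $\Lambda>0$, and let $V$, $R$ and $\zeta V+R'$ belong to $L^2(\mathbb R_\zeta)$. Then $\hat V$ is continuous and*
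$$
j_\Lambda(V,R):=\Lambda^2\|V\|^2+\|R\|^2+\|\zeta V+R'\|^2-2\operatorname{Re}\langle V,R\rangle\ge J(\Lambda)\,|\hat V(0)|^2 .
$$
*The infimum of $j_\Lambda$ over $V,R\in C_0^\infty$ with $\int V=1$ equals $J(\Lambda)$. In particular, $J$ is nondecreasing.*

*Proof.* Put $f=\hat V$ and $f_1=\hat R-f$. Since $f'+\nu\hat R\in L^2$, we have $f\in H^1_{loc}$. By Plancherel's theorem,
$$
2\pi j_\Lambda=\int\Big((\Lambda^2-1)|f|^2+|f_1|^2+|f'+\nu f+\nu f_1|^2\Big)d\nu\ge\int\Big((\Lambda^2-1)|f|^2+\frac{|f'+\nu f|^2}{1+\nu^2}\Big)d\nu .
$$
Equality holds when $f_1=-\nu(f'+\nu f)/(1+\nu^2)$.

Let $H>0$ be the decaying solution of $H''=\Lambda^2(1+\nu^2)H$ on $[0,\infty)$. Then $H'<0$. This solution is the parabolic cylinder function $U(\Lambda/2,\sqrt{2\Lambda}\,\nu)$. Its values at the origin [12, (12.2.6)–(12.2.7)] give
$$
-\frac{H'(0)}{H(0)}=2\sqrt\Lambda\;\frac{\Gamma((3+\Lambda)/4)}{\Gamma((1+\Lambda)/4)} .
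$$
Set $f_0=\nu H-H'>0$ and $q=(1-\Lambda^2)H/f_0$. Then $q$ is bounded, $q(0)=-\pi J(\Lambda)$, and differentiation shows that
$$
f_0'+\nu f_0=(1+\nu^2)qf_0,\qquad q'=2\nu q+\Lambda^2-1-(1+\nu^2)q^2 .
$$
Consequently, for $\nu>0$,
$$
(\Lambda^2-1)|f|^2+\frac{|f'+\nu f|^2}{1+\nu^2}=\frac{|f'+\nu f-(1+\nu^2)qf|^2}{1+\nu^2}+(q|f|^2)' .
$$
Since $f$ tends to zero along a sequence $\nu\to\infty$, the integral over $\nu>0$ is at least $\pi J(\Lambda)|f(0)|^2$. Reflection gives the same bound for $\nu<0$. This proves the inequality.

Equality holds for $f(\nu)=f_0(|\nu|)$ and the above choice of $f_1$. For this pair the norm $\|(1+|\zeta|)V\|+\|R\|_{H^1}$ is finite. Both $j_\Lambda$ and $\int V$ are continuous in this norm, and $C_0^\infty$ pairs are dense. ∎

For $V$, $R$ and $\beta\zeta V+R'$ in $L^2$, define the limit form
$$
\mathsf w_s(V,R)=\frac{s^2}{\kappa^2}\|V\|^2+\frac{s}{a^2}\|R\|^2+\|\beta\zeta V+R'\|^2-2\beta\operatorname{Re}\langle V,R\rangle+m\Big(\frac\kappa{a^2}\Big)^p|\hat V(0)|^2 .
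$$
The first four terms describe the core. The last term is the least energy of the two edges when the amplitudes of their zero-energy solutions differ by $\hat V(0)$.

**Lemma 3.** *Let $s>0$ and $\gamma=\gamma(\tau,\kappa)$.*

*(a) If $s>\gamma$ and $V\neq0$, then $\mathsf w_s(V,R)>0$.*

*(b) If $R(0)=0$ and $V\ne0$, then $\mathsf w_s(V,R)>0$.*

*(c) If $s<\gamma$, then $\mathsf w_s(V,R)<0$ for some $V,R\in C_0^\infty$ with $\int V=1$.*

*Proof.* Put $c=\sqrt s/a$, $V(\zeta)=cV_1(c\zeta)$ and $R(\zeta)=\beta c^{-1}R_1(c\zeta)$. The first four terms of $\mathsf w_s$ become $a\beta^2s^{-1/2}j_\Lambda(V_1,R_1)$ with $\Lambda=s^{3/2}/(a\beta\kappa)$. Lemma 2 and (2.5) now give (c) and $\mathsf w_\gamma\ge0$. If $V\neq0$, then $\mathsf w_s$ increases strictly with $s$, and (a) follows.

If $R(0)=0$, integration by parts gives
$$
\|\beta\zeta V+R'\|^2-2\beta\operatorname{Re}\langle V,R\rangle=\|\beta\zeta V+R'-R/\zeta\|^2 .
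$$
Indeed, the boundary term $|R|^2/\zeta$ tends to zero at the origin because $R\in H^1_{loc}$, and along a sequence at infinity because $R\in L^2$. This proves (b). ∎

### 4.2. Uniform bounds for long waves

**Proposition 2.** *Let $\theta>0$, and let $\kappa$ and $s$ range over compact subsets of $(0,\infty)$. There are $c,C>0$ such that, for small $\varepsilon$ and all $\tau\in[0,T]$:*

*(a) $\mathsf W_s\ge c\,\mathsf N$ if $s\ge\gamma(\tau,\kappa)+\theta$;*

*(b) $\mathsf W_s(X)\ge c\,\mathsf N(X)-C\varepsilon^{-1}|r(z_0)|^2$ for all $X=(\xi,r)$;*

*(c) $\mathsf W_s(X)\le-c\,\mathsf N(X)$ for some nonzero $X\in C_0^\infty\times C_0^\infty$ if $s\le\gamma(\tau,\kappa)-\theta$.*

*Proof.* We argue by contradiction along a sequence on which $\varepsilon\to0$ and $(\tau,\kappa,s)$ converges. We suppress the index on these parameters. Put
$$
\zeta=\hat z/\varepsilon,\qquad \xi=\varepsilon^{-1/2}U(\zeta),\qquad r=\varepsilon^{1/2}R(\zeta),\qquad V=U',\qquad B_\varepsilon(\zeta)=B/\varepsilon,\qquad g=B_\varepsilon V+R' .
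$$
Then
$$
\varepsilon\|\xi'\|=\|V\|,\qquad \varepsilon^{-1}\|r\|=\|R\|,\qquad\|B\xi'+r'\|=\|g\|,\qquad\langle B'\xi',r\rangle=\langle B_\varepsilon'V,R\rangle .
$$
Also, $B_\varepsilon\to\beta\zeta$ in $C^1_{loc}$.

Suppose that (a) or (b) fails. Then there are $X_n$ with $\mathsf N(X_n)=1$ and $\limsup\mathsf W_s(X_n)\le0$. In case (b) we also have $R_n(0)\to0$, because $\mathsf W_s(X_n)$ is bounded. Along a subsequence, $V_n$, $R_n$ and $g_n$ converge weakly in $L^2$ to $V$, $R$ and $g=\beta\zeta V+R'$. The $R_n$ are bounded in $H^1_{loc}$, so they converge locally uniformly.

*Step 1: the indefinite term.* Let $\lambda\ge1$. Let $\vartheta_\lambda$ be a cut-off function that vanishes for $|\zeta|\le\lambda$, equals $1$ for $|\zeta|\ge2\lambda$ and satisfies $|\vartheta_\lambda'|\lesssim1/\lambda$. Substituting $V_n=(g_n-R_n')/B_\varepsilon$, we obtain
$$
2\operatorname{Re}\langle\vartheta_\lambda B_\varepsilon'V_n,R_n\rangle=2\operatorname{Re}\Big\langle\vartheta_\lambda\frac{B_\varepsilon'}{B_\varepsilon}g_n,R_n\Big\rangle+\int\Big(\vartheta_\lambda\frac{B_\varepsilon'}{B_\varepsilon}\Big)'|R_n|^2\,d\zeta=O(\lambda^{-1}+\varepsilon)
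$$
by (2.3). On $|\zeta|\le2\lambda$ we can pass to the limit. Hence $\operatorname{Re}\langle B_\varepsilon'V_n,R_n\rangle\to\beta\operatorname{Re}\langle V,R\rangle$. The remaining terms of $\mathsf W_s(X_n)$ add up to at least $\min\{s^2,1\}$. Therefore this limit is positive, and $V\ne0$.

*Step 2: the edges.* For $|\hat z|\ge\lambda\varepsilon$ put $\chi_n=\xi_n+r_n/B$, regarded as a function of $\hat z$. Then $B\chi_n'=B\xi_n'+r_n'-B'r_n/B$. By (2.3), the last term has norm $O(\lambda^{-1}+\varepsilon)$ in this region. Thus
$$
a^{-2}\mathsf P(X_n)\ge\|g_n\|^2_{L^2(-\lambda,\lambda)}+P_n^++P_n^--O(\lambda^{-1}+\varepsilon), \tag{4.1}
$$
where the quantities
$$
P_n^\pm=\int_{\pm\hat z>\lambda\varepsilon}B^2\big(|\chi_n'|^2+l^2|\chi_n|^2\big)\,dz
$$
are bounded.

Fix $Z\ge1$. Since $\varepsilon\int_{\lambda\varepsilon}^ZB^{-2}\,d\hat z\le C/\lambda+C_Z\varepsilon$, the oscillation of $\varepsilon^{1/2}\chi_n$ on $[\lambda\varepsilon,Z]$ is $O(\lambda^{-1/2})+o(1)$. Moreover,
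$$
P_n^+\ge l\,|\chi_n(Z)|^2\inf_{\hat z>Z}B^2\quad(p=1),\qquad P_n^+\ge l^2\min_{[\lambda\varepsilon,Z]}|\chi_n|^2\int_{\lambda\varepsilon}^ZB^2\,d\hat z\quad(p=2).
$$
The same holds on the other edge. Recall that $l^p=\varepsilon(\kappa/a^2)^p$ and that $Z$ is arbitrary. It follows that the numbers $\alpha_n^\pm=\varepsilon^{1/2}\chi_n(\pm\lambda\varepsilon)$ are bounded and
$$
P_n^\pm\ge m_\pm(\kappa/a^2)^p|\alpha_n^\pm|^2-O(\lambda^{-1/2})-o(1). \tag{4.2}
$$
We also have $m_+|\alpha_n^+|^2+m_-|\alpha_n^-|^2\ge m|\alpha_n^+-\alpha_n^-|^2$ and
$$
\alpha_n^+-\alpha_n^-\to\Theta(\lambda):=\int_{-\lambda}^\lambda V\,d\zeta+\frac{R(\lambda)+R(-\lambda)}{\beta\lambda}.
$$

The function $V+(R/(\beta\zeta))'=(g-R/\zeta)/(\beta\zeta)$ is integrable on $|\zeta|>1$, so $\Theta(\infty)$ exists. It equals $\hat V(0)$. To see this, let $\lambda\to\infty$ in
$$
\int Ve^{-\zeta^2/\lambda^2}d\zeta=\int_0^\infty\Theta(\zeta)\,\frac{2\zeta}{\lambda^2}\,e^{-\zeta^2/\lambda^2}d\zeta+O(\lambda^{-3/2}\|R\|).
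$$

Now insert (4.2) in (4.1), and let first $n\to\infty$ and then $\lambda\to\infty$. Together with Step 1 and weak lower semicontinuity, this gives
$$
a^2\mathsf w_s(V,R)\le\liminf\mathsf W_s(X_n)\le0 .
$$
This contradicts Lemma 3(a) or 3(b), and so proves (a) and (b).

*Step 3: a negative direction.* For (c), take $V$ and $R$ from Lemma 3(c) for the limiting parameters. Let $U$ be the primitive of $V$ with $U(\pm\infty)=\pm m/m_\pm$. Let $\vartheta\in C_0^\infty$ be real, even and equal to $1$ near the origin. Set
$$
\xi=\varepsilon^{-1/2}U(\hat z/\varepsilon)\,\vartheta(l\hat z),\qquad r=\varepsilon^{1/2}R(\hat z/\varepsilon). \tag{4.3}
$$
Fix a $\zeta$-interval that contains the origin and the supports of $V$ and $R$. On it, $\vartheta(l\hat z)=1$ for small $\varepsilon$, and the contribution to $a^{-2}\mathsf W_s$ tends to the first four terms of $\mathsf w_s$.

Outside this interval, the contribution to $\mathsf M$ is $O(\varepsilon l)$. The contribution to $a^{-2}\mathsf P$ is
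$$
\sum_\pm\frac{m^2l^2}{m_\pm^2\,\varepsilon}\int_{\pm\hat z>0}B^2\,(\vartheta'^2+\vartheta^2)(l\hat z)\,dz+o(1)\ \longrightarrow\ c_\vartheta\,m\Big(\frac\kappa{a^2}\Big)^p .
$$
Here $c_\vartheta=1$ if $p=2$. If $p=1$, then $c_\vartheta=\int_0^\infty(\vartheta'^2+\vartheta^2)$, which is as close to $1$ as we wish when $\vartheta$ approximates $e^{-|\cdot|}$ in $H^1$. So $\mathsf W_s(X)$ has a negative limit, while $\mathsf N(X)$ has a finite positive limit. This proves (c). ∎

### 4.3. Uniform bounds for short waves

In this subsection the constants depend only on the sheet. Put
$$
k_-=\min\{k,1\},\qquad h=k_-^p,\qquad \mu=\big(h\max\{k,1\}\big)^{-1}.
$$
Let $\|\cdot\|_{(d)}$ be the $L^2$ norm on $|\hat z|<d$. For $0<\rho\le h$, let $\langle\psi\rangle$ be the mean of $\psi$ over $|\hat z|<\rho$.

Fix a real even function $\vartheta_0\in C_0^\infty(-1,1)$ that equals $1$ near the origin and has $\int\vartheta_0=0$. The cut-off Coulomb potential is
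$$
Q=\big(1-\vartheta_0(\hat z/\rho)\big)B''/B .
$$
By (2.3), $Q^2+|Q_\tau|\lesssim1+(|\hat z|+\rho)^{-2}$. Up to a uniformly bounded function, $Q$ is odd in $\hat z$. This is the cancellation of logarithms required in [8, Corollary 4]. Using the $\frac12$-Hölder continuity of $H^1$ functions for the first bound and Hardy's inequality for the second, we get, uniformly in $\rho$,
$$
|\langle Q\psi,\psi\rangle|\lesssim\|\psi\|_{H^1}^2,\qquad\int(Q^2+|Q_\tau|)|\psi|^2\,dz\lesssim\|\psi\|_{H^1}^2+\rho^{-1}|\psi(z_0)|^2 . \tag{4.4}
$$

**Lemma 4.** *There are $C_0,c_0>0$ such that, for all $k>0$ and $\rho\le c_0h$, the form*
$$
\mathsf h(\psi)=\|\psi\|_1^2+\langle Q\psi,\psi\rangle+C_0h^{-1}|\langle\psi\rangle|^2
$$
*satisfies*
$$
k^2\|\psi\|^2+k_-^2\|\psi'\|^2+\|\psi'\|_{(h)}^2+h^{-1}|\psi(z_0)|^2\lesssim\mathsf h(\psi).
$$

*Proof.* The case $k>1$ follows from the case $k=1$ by adding $a^{-4}(k^2-1)\|\psi\|^2$. So let $k\le1$.

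Write $\psi=\psi_0+v\vartheta_0(\hat z)$ with $v=\psi(z_0)$, and put $\chi=\psi_0/B$. Since $\psi_0(z_0)=0$, integration by parts on each edge gives
$$
P:=\|B\chi'\|^2+l^2\|B\chi\|^2=\|\psi_0\|_1^2+\int\frac{B''}{B}|\psi_0|^2\,dz .
$$
At $\hat z=\pm1$ we have $|\chi|^2\lesssim P/h$. For $p=1$ this is the trace inequality on the half-lines $|\hat z|>1$, and for $p=2$ it is the trace inequality on $1<|\hat z|<2$. We combine it with Hardy's inequality $\int_0^1|\chi-\chi(1)|^2\le4\int_0^1\hat z^2|\chi'|^2$, the identity $\psi_0'=B\chi'+B'\chi$ and (2.3). This yields
$$
\|\chi\|_{(d)}^2+\|\psi_0'\|_{(d)}^2\lesssim(1+d/h)P\quad(0<d\le1),\qquad\|\psi_0\|_{H^1}^2\lesssim k^{-2}P . \tag{4.5}
$$

Let $\mathsf h_0$ be the form $\mathsf h$ without its last term. By (4.4), (4.5) and the boundedness of $QB$,
$$
|\mathsf h_0(\psi_0)-P|\lesssim\rho P,\qquad|\mathsf h_0(\psi_0,\vartheta_0)|\lesssim(P/h)^{1/2},\qquad|\mathsf h_0(\vartheta_0)|\lesssim1 .
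$$
Hence $\mathsf h_0(\psi)\ge P/2-C_1|v|^2/h$ for small $\rho$. In addition,
$$
|\langle\psi\rangle-v|^2\le\rho\|\psi'\|_{(\rho)}^2\lesssim\rho(P+|v|^2).
$$
Choose $C_0=2C_1+2$, and then choose $c_0$ small. We obtain $\mathsf h(\psi)\ge P/4+|v|^2/(2h)$. The lemma now follows from (4.5). ∎

**Proposition 3.** *If $\kappa$ is large enough and $\varepsilon$ is small enough, then*
$$
G(\tau',\tau,k)\lesssim\varepsilon^{-3}\exp\big(C(\kappa^{-2/5}+\varepsilon^{2/5})\,\varepsilon^{-2}(\tau-\tau')\big).
$$

*Proof.* Take $\rho=\mu^{1/5}\omega^{-2/5}$. Then $\rho/h=\kappa^{-(6p+2)/5}$ for $k\le1$, and $\rho/h\le\eta^{2/5}$ for $k\ge1$. So Lemma 4 applies.

Put $F=\|\varphi\|_1^2+\mathsf h(\psi)$. Lemma 4 and the inequality $\|f\|_\infty^2\le\|f\|\|f'\|$ give
$$
\|\varphi\|_\infty^2\lesssim\mu F,\qquad\sup_{|\hat z|\le\rho}|\psi|^2\lesssim h^2\mu F,\qquad\|\psi'\|_{(\rho)}^2\lesssim F,\qquad\|\psi\|_{H^1}^2\lesssim k_-^{-2}F . \tag{4.6}
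$$
Note that $\rho\mu\le h\mu\le1$.

We differentiate $F$ along (2.4). The terms containing $\omega\langle BK\psi,\varphi\rangle$ cancel, and we obtain
$$
\begin{aligned}
\tfrac12F_\tau={}&\operatorname{Re}\,i\omega\langle(B''-BQ)\psi,\varphi\rangle-a^2\|K\psi\|^2-a^2\operatorname{Re}\langle Q\psi,K\psi\rangle+\tfrac12\langle Q_\tau\psi,\psi\rangle\\
&+C_0h^{-1}\operatorname{Re}\big(\overline{\langle\psi\rangle}\,\partial_\tau\langle\psi\rangle\big)+O(F).
\end{aligned} \tag{4.7}
$$
We have $B''-BQ=\vartheta_0(\hat z/\rho)B''$, and $\vartheta_0$ has mean zero. By (4.6), the first term is therefore at most
$$
C\omega\rho^{3/2}\|(B''\psi\bar\varphi)'\|_{(\rho)}\lesssim\omega\rho^{3/2}\mu^{1/2}F .
$$
By (4.4) and (4.6), the sum of the third and fourth terms is at most
$$
\tfrac12a^2\|K\psi\|^2+C(k_-^{-2}+\mu/\rho)F .
$$

For the fifth term we use
$$
\partial_\tau\langle\psi\rangle=i\omega\langle B\varphi\rangle-a^2\langle K\psi\rangle+(z_0)_\tau\langle\psi'\rangle .
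$$
Since $|\langle B\rangle|\lesssim\rho^2$, we have $|\langle B\varphi\rangle|\lesssim\rho^{3/2}\|\varphi'\|+\rho^2\|\varphi\|_\infty\lesssim\rho^{3/2}F^{1/2}$. So the fifth term is at most
$$
C(\mu F)^{1/2}\big(\omega\rho^{3/2}F^{1/2}+\rho^{-1/2}\|K\psi\|+\rho^{-1/2}F^{1/2}\big)\le\tfrac12a^2\|K\psi\|^2+C\big(\omega\rho^{3/2}\mu^{1/2}+\mu/\rho+1\big)F .
$$

With our choice of $\rho$, these bounds give
$$
F_\tau\lesssim(\mu^{4/5}\omega^{2/5}+k_-^{-2})F .
$$
For $k\le1$ the bracket equals $\kappa^{(2-4p)/5}\varepsilon^{-2}+\kappa^{-2}\varepsilon^{-2/p}$, which is at most $2\kappa^{-2/5}\varepsilon^{-2}$. For $k\ge1$ it is at most $2\eta^{-2/5}\le2\varepsilon^{-8/5}$.

Finally, Lemma 4 and (4.4) show that $k_-^2\mathcal E\lesssim F\lesssim k_-^{-4}\mathcal E$. Since $k_-\ge\varepsilon$, the proposition follows from Gronwall's inequality. ∎

### 4.4. End of the proof

*The upper bound.* Given $\theta$, Proposition 3 provides $\kappa_1$ such that (i) holds for $\kappa\ge\kappa_1$ and small $\varepsilon$.

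For $k\le\eta^2$ we use (4.7) with $Q$ and $C_0$ replaced by zero. Since
$$
\omega|\langle B''\psi,\varphi\rangle|\le\omega\|B'\|\big(\|\psi'\|\|\varphi\|_\infty+\|\psi\|_\infty\|\varphi'\|\big)\lesssim\omega k^{-1/2}\mathcal E\le\mathcal E,
$$
we get $G\lesssim1$ in this range.

It remains to consider $k\ge\eta^2$ and $\kappa\le\kappa_1$. By the first bound in (3.1), there is $\kappa_0>0$ such that $\mathsf W_\theta\ge c\,\mathsf N$ for $\kappa\le\kappa_0$. For these $\kappa$ we take $s=\theta$. On $[0,T]\times[\kappa_0,\kappa_1]$ we take a smooth function $s$ with $\gamma+\theta/2\le s\le\gamma+\theta$ and apply Proposition 2(a).

In both cases $E\asymp\mathsf M(\dot Y)+\mathsf N(Y)$, and (3.4) gives $\dot E\lesssim\varepsilon E$. Choose $\xi(\tau')=0$ and $Y(\tau')=X(\tau')$. Then
$$
E(\tau')\lesssim\varepsilon^{-2}k^{-2}\mathcal E(\tau')\le\varepsilon^{-18}\mathcal E(\tau').
$$
By (3.2),
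$$
G(\tau',\tau,k)\lesssim\varepsilon^{-11}\exp\Big(\varepsilon^{-2}\int_{\tau'}^\tau(\gamma+\theta+C\varepsilon)\Big).
$$
Since $\theta$ is arbitrary, this proves (i).

*The lower bound.* We may assume that $2\theta<\gamma$ on $[0,T]\times\mathcal K$. On this set choose a smooth function $s$ with $\gamma-\theta\le s\le\gamma-\theta/2$.

Let $X(0)$ be the pair from Proposition 2(c), and let $\dot\xi(0)=s\xi(0)$. These data determine $\varphi(0)$ and $\psi(0)$. We have $\mathsf M(\dot Y(0))=0$, so $E(0)<0$.

**Proposition 4.** *For small $\varepsilon$, $\varepsilon^2\le\tau\le T$ and $0\le\tau'\le\tau$, this solution satisfies*
$$
\big(\mathsf M(\dot X)+\mathsf N(X)\big)(\tau')\lesssim\varepsilon^{-1}|\psi(\tau,z_0(\tau))|^2\exp\Big(-2\varepsilon^{-2}\int_{\tau'}^\tau s\Big). \tag{4.8}
$$

*Proof.* Consider the bounded self-adjoint operator that represents $\mathsf W_s$ in the inner product $\mathsf N$. By Proposition 2(b), it is bounded below by $c$ on a subspace of codimension one. So its spectrum below $c$ consists of at most one eigenvalue. By Proposition 2(c), this eigenvalue exists and is at most $-c$. Thus the operator has a uniformly bounded inverse:
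$$
\mathsf N(Z)^{1/2}\lesssim\sup_{\mathsf N(Z_1)=1}|\mathsf W_s(Z,Z_1)|\qquad\text{for all } Z\in H^1\times H^1. \tag{4.9}
$$

Divide the fast-time interval $[0,\tau/\varepsilon^2]$ into intervals of lengths between $1$ and $2$. Let $[\sigma_0,\sigma_1]$ be one of them, and assume that $E(\sigma_0)\le0$. Put
$$
\mathsf n=\max_{[\sigma_0,\sigma_1]}\mathsf N(Y),\qquad\mathsf d=\int_{\sigma_0}^{\sigma_1}(\mathsf D+2s\mathsf M)(\dot Y)\,d\sigma .
$$
We claim that $\mathsf n\lesssim\mathsf d$.

By (3.1), the forms $\mathsf M$ at different times of the interval are comparable, and so are the forms $\mathsf N$. The form $\mathsf W_s$ varies by $O(\varepsilon)\mathsf N$. By (3.4), $E\le C\varepsilon\mathsf n$ on the interval. The first bound in (3.1) then gives
$$
\mathsf M(\dot Y)+\mathsf N(Y)\lesssim\varepsilon\mathsf n+(\mathsf M+\mathsf D)(Y). \tag{4.10}
$$

Choose $\vartheta\in C_0^\infty(\sigma_0,\sigma_1)$ with $\int\vartheta=1$ and $|\vartheta|+|\dot\vartheta|\lesssim1$, and let $Y_*=\int\vartheta Y\,d\sigma$. Pair (3.3) with $\vartheta(\sigma)Z_1$, integrate in $\sigma$, and integrate the first term by parts. With the forms taken at time $\sigma_0$, we find
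$$
|\mathsf W_s(Y_*,Z_1)|\lesssim(\mathsf d^{1/2}+\varepsilon\mathsf n^{1/2})\,\mathsf N(Z_1)^{1/2}.
$$
By (4.9), $\mathsf N(Y_*)\lesssim\mathsf d+\varepsilon^2\mathsf n$. Integrating $\dot Y$ in time gives $(\mathsf M+\mathsf D)(Y-Y_*)\lesssim\mathsf d$ on the interval. Now (4.10) yields $\mathsf n\lesssim\mathsf d+\varepsilon\mathsf n$, which proves the claim.

For small $\varepsilon$, the claim and (3.4) imply
$$
E(\sigma_1)\le E(\sigma_0)-c\,\mathsf n .
$$
By induction this holds on every interval of the partition. Hence each of the numbers $\mathsf n$ is at most $-CE$, with $E$ evaluated at the final time $\tau$. By (4.10), the same bound holds for $\mathsf M(\dot Y)+\mathsf N(Y)$ at all earlier times.

At the final time, Proposition 2(b) gives
$$
-E\le-\mathsf W_s(Y)\lesssim\varepsilon^{-1}|\psi(\tau,z_0)|^2\exp\Big(-2\varepsilon^{-2}\int_0^\tau s\Big).
$$
Returning from $Y$ to $X$, we obtain (4.8). ∎

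Since $\mathsf N(X(0))>0$, inequality (4.8) shows that $(\varphi,\psi)\ne0$. Normalize the solution by $\mathcal E(0)=1$. Then (3.2) and (4.8) with $\tau'=0$ give
$$
|\psi(\tau,z_0)|\gtrsim\varepsilon^{5/2}\exp\Big(\varepsilon^{-2}\int_0^\tau s\Big).
$$
Moreover $\mathcal E(\tau)\gtrsim k|\psi(\tau,z_0)|^2\gtrsim\varepsilon|\psi(\tau,z_0)|^2$. This proves (ii) and completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

We use a bootstrap of the type introduced by Guo and Strauss [9]. In this section $\|\cdot\|$ is the $L^2$ norm over one period, and $n_1,n_2,n_3$ are absolute constants. The period is large, so the Sobolev constants are uniform.

By (2.6), (2.8) and compactness, we may decrease $\theta$ so that
$$
\gamma(\tau,j\kappa)+\theta\le2\big(\gamma(\tau,\kappa)-\theta\big)\qquad\text{for all } j\in\mathbb N,\ \tau\in[0,T].
$$
Let $s$ and $(\varphi,\psi)$ be as in Proposition 4, with $X(0)$ a multiple of the pair (4.3). Normalize the solution by $|\psi(T,z_0(T))|=\delta$, where $\delta$ will be a power of $\varepsilon$. Let $w^{\rm lin}$ be the real part of the corresponding perturbation of $(u,b)$, and set
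$$
\mathsf e(\tau)=\exp\Big(-\varepsilon^{-2}\int_\tau^Ts\Big)\le1 .
$$
By (3.2), (4.8) and the explicit form of (4.3),
$$
\|w^{\rm lin}(\tau)\|\lesssim\varepsilon^{-n_1}\delta\,\mathsf e(\tau),\qquad\|w^{\rm lin}(0)\|_{H^N}\le C_N\,\varepsilon^{-n_1-N}\delta\,\mathsf e(0)\quad\text{for every } N. \tag{5.1}
$$

Let $\mathcal U(\tau,\tau')$ be the linearized propagator on periodic divergence-free $L^2$ fields. On the harmonics $\pm jk$, $j\ge1$, its norm is $G(\tau',\tau,jk)$. On the zero harmonic both fields are parallel to the $x$-axis. They are only stretched and diffused, so the norm there is bounded. Theorem 1(i) and the choice of $\theta$ therefore give
$$
\|\mathcal U(\tau,\tau')\|\le\varepsilon^{-12}\,\mathsf e(\tau)^2/\mathsf e(\tau')^2 . \tag{5.2}
$$

Let $w=(\tilde u,\tilde b)$ solve the nonlinear equations with $w(0)=w^{\rm lin}(0)$. With $D_\tau=\partial_\tau+\eta^{-1}u_0\cdot\nabla$ and a periodic pressure $\pi$, these equations are
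$$
\begin{aligned}
\eta D_\tau\tilde u+\tilde u\cdot\nabla(u_0+\tilde u)+\nabla\pi&=(b_0+\tilde b)\cdot\nabla\tilde b+\tilde b\cdot\nabla b_0,\\
\eta D_\tau\tilde b+\tilde u\cdot\nabla(b_0+\tilde b)&=(b_0+\tilde b)\cdot\nabla\tilde u+\tilde b\cdot\nabla u_0+\eta\Delta\tilde b,
\end{aligned}
$$
and both fields are divergence free. In the variables $(x/a,ay)$ the operator $D_\tau$ becomes $\partial_\tau$, the period is fixed and all coefficients are bounded. The standard energy method gives a smooth solution that persists as long as $\|w\|_{H^3}$ stays bounded.

In the $H^3$ energy identity, the top-order terms containing $b_0+\tilde b$ cancel. The matrix $\eta^{-1}\nabla u_0$ is bounded and constant in space. Hence
$$
\frac d{d\tau}\|w\|_{H^3}^2+2\|\nabla\tilde b\|_{H^3}^2\le C\big(1+\eta^{-1}\|w\|_{H^3}\big)\|w\|_{H^3}^2+C\eta^{-1}\|\tilde u\|_{H^3}\|\tilde b\|_{H^3}.
$$
By interpolation, the last term is at most $\|\tilde u\|_{H^3}^2+\|\nabla\tilde b\|_{H^3}^2+C\eta^{-8}\|\tilde b\|^2$. So, as long as $\|w\|_{H^3}\le\eta$,
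$$
\|w(\tau)\|_{H^3}\lesssim\|w(0)\|_{H^3}+\eta^{-4}\sup_{\tau'\le\tau}\|w(\tau')\|. \tag{5.3}
$$

Consider the largest time interval starting at $0$ on which
$$
\|w\|_{H^3}\le\eta,\qquad\|w-w^{\rm lin}\|\le\delta\,\mathsf e . \tag{5.4}
$$
Since $\mathsf e$ is increasing, (5.1) and (5.3) give $\|w\|_{H^3}\lesssim\varepsilon^{-n_2}\delta\,\mathsf e$ on this interval. The quadratic terms have $L^2$ norm $O(\|w\|_{H^3}^2)$. By Duhamel's formula and (5.2),
$$
\|(w-w^{\rm lin})(\tau)\|\lesssim\eta^{-1}\int_0^\tau\|\mathcal U(\tau,\tau')\|\,\|w(\tau')\|_{H^3}^2\,d\tau'\lesssim\varepsilon^{-n_3}\delta^2\,\mathsf e(\tau)^2 .
$$
Take $\delta=\varepsilon^{n}$ with a fixed $n>\max\{n_3,\,2n_2,\,n_2+4\}$. For small $\varepsilon$, both inequalities in (5.4) are then strictly improved. Hence the solution exists on $[0,T]$, and
$$
\|(w-w^{\rm lin})(T)\|+\|w(T)\|_{L^\infty}^2=o(\delta). \tag{5.5}
$$

It remains to estimate the reconnected flux at $\tau=T$. For $|y-y_0|\le1$ we have
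$$
A(x,y)-A(x,y_0)\ge c(y-y_0)^2-\|w\|_{L^\infty}|y-y_0| .
$$
By (5.5), the minimum of $A(x,\cdot)$ over this interval differs from $A(x,y_0)$ by $o(\delta)$.

The contribution of $w^{\rm lin}$ to the first Fourier coefficient of $A(\cdot,y_0)$ has modulus $\delta/2$. The period is $2\pi a/k$ and $|f(z_0)|^2\le\|f\|_1^2/(2l)$, so the contribution of $w-w^{\rm lin}$ is $O(\|w-w^{\rm lin}\|)=o(\delta)$. The oscillation of a real function is at least the modulus of its first Fourier coefficient. Therefore
$$
\mathcal R(T)\ge\delta/4\ge\varepsilon^{n+1}.
$$
Finally, (5.1) gives the required bound for $\|w(0)\|_{H^N}$ with $2\theta$ in place of $\theta$. Since $\theta$ is arbitrary, Theorem 2 holds with $n_0=n+1$. ∎

## References

1. E. M. Barston, Stability of the resistive sheet pinch, *Phys. Fluids* 12 (1969), 2162.
2. S. V. Bulanov, S. I. Syrovatskii, J. Sakai, Stabilizing influence of plasma flow on dissipative tearing instability, *JETP Lett.* 28 (1978), 177.
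3. P. Caro, G. Ciampa, R. Lucà, Magnetic reconnection in magnetohydrodynamics, arXiv:2209.09600.
4. L. Comisso, M. Lingam, Y.-M. Huang, A. Bhattacharjee, General theory of the plasmoid instability, *Phys. Plasmas* 23 (2016), 100702.
5. B. Coppi, R. Galvão, R. Pellat, M. Rosenbluth, P. Rutherford, Resistive internal kink modes, *Sov. J. Plasma Phys.* 2 (1976), 533.
6. R. Feola, L. Franzoi, R. Montalto, C. Peña, Long-wave instability of periodic shear flows with constant magnetic field for the 2D resistive MHD equations, arXiv:2607.25836.
7. H. P. Furth, J. Killeen, M. N. Rosenbluth, Finite-resistivity instabilities of a sheet pinch, *Phys. Fluids* 6 (1963), 459.
8. Yu. Golovaty, Quantum graphs: Coulomb-type potentials and exactly solvable models, *Ann. Henri Poincaré* 24 (2023); arXiv:2207.10403.
9. Y. Guo, W. A. Strauss, Instability of periodic BGK equilibria, *Comm. Pure Appl. Math.* 48 (1995), 861.
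10. Y. Guo, I. Tice, Linear Rayleigh–Taylor instability for viscous, compressible fluids, *SIAM J. Math. Anal.* 42 (2010), 1688.
11. N. F. Loureiro, A. A. Schekochihin, S. C. Cowley, Instability of current sheets and formation of plasmoid chains, *Phys. Plasmas* 14 (2007), 100703.
12. *NIST Digital Library of Mathematical Functions*, Chapter 12.
13. F. Pegoraro, T. J. Schep, Theory of resistive modes in the ballooning representation, *Plasma Phys. Control. Fusion* 28 (1986), 647.
14. F. Pucci, M. Velli, Reconnection of quasi-singular current sheets: the "ideal" tearing mode, *Astrophys. J. Lett.* 780 (2014), L19.
15. F. Pucci, M. Velli, A. Tenerani, D. Del Sarto, Onset of fast "ideal" tearing in thin current sheets: dependence on the equilibrium current profile, arXiv:1801.08412.
16. B. U. Ö. Sonnerup, E. R. Priest, Resistive MHD stagnation-point flows at a current sheet, *J. Plasma Phys.* 14 (1975), 283.
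17. T. Tajima, K. Shibata, *Plasma Astrophysics*, Addison-Wesley, 1997.
18. H. Tasso, Energy principle for two-dimensional resistive instabilities, *Plasma Phys.* 17 (1975), 1131.
19. E. A. Tolman, N. F. Loureiro, D. A. Uzdensky, Development of tearing instability in a current sheet forming by sheared incompressible flow, *J. Plasma Phys.* 84 (2018), 905840115.
20. Resistive tearing: numerical exploration of nonmodal effects, arXiv:2410.23309.
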